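\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{subsection}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ef}{\mathcal{E}^{\mathbb{R},f}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\hA}{\widehat{\mathcal{A}}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\hW}{\widehat{\mathcal{W}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\hM}{\widehat{\mathcal{M}}}
\newcommand{\shl}{\mathcal{L}}
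\newcommand{\shs}{\mathcal{S}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\BA}{\mathfrak{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\newcommand{\bnum}{\begin{enumerate}[{\rm(i)}]}
\newcommand{\bna}{\begin{enumerate}[{\rm(a)}]}
\newcommand{\ee}{\end{enumerate}}

\begin{document}

\title[Riemann-Hilbert correspondence]{Riemann-Hilbert correspondence for non-holonomic systems at generic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the structure theorem of Sato-Kawai-Kashiwara, operators of infinite order transform any non-holonomic system of linear partial differential equations into a sum of de Rham systems, at a generic point of its characteristic variety. Such operators erase the irregularity of the system.

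We classify these systems, at generic points, by operators of finite order. The classification is an equivalence with a category of Stokes data carried by a transversal to the bicharacteristic leaves. It holds for any codimension, multiplicity and irregularity. We deduce that tempered microlocal operators split any such system into scalar systems. The formal classification is due to Malgrange and Rodrigues.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Regular holonomic $\D$-modules are classified by their sheaves of solutions~\cite{Kas84}. For an irregular module these sheaves forget the exponential factors and the Stokes multipliers. D'Agnolo and Kashiwara~\cite{DK16} showed how to retain this information, building on the normal forms of Kedlaya~\cite{Ked11} and Mochizuki~\cite{Moc11}.

Most linear systems, starting with a single equation in several variables, are not holonomic. We ask here what their Stokes data are.

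\subsection{}
Let $X$ be a complex manifold, $\E_X$ the ring of microdifferential operators, and $\M$ a coherent $\E_X$-module. Consider a generic point of a non-Lagrangian component of its support. Sato, Kawai and Kashiwara~\cite[Chap.~II, \S5.3]{SKK73} proved that, after a quantized contact transformation, $\M$ becomes a direct sum of partial de Rham systems
\[
D_{x_1}u=\dots=D_{x_d}u=0
\]
over the ring $\E_X^\infty$ of operators of infinite order. Like the classical solution functor, this does not see irregularity. For example, it identifies the heat operator $D_x^2-D_t$ with $D_x^2$.

Operators of finite order suffice for systems with regular singularities in the sense of Kashiwara-Oshima~\cite{KO77}. For irregular systems, Malgrange~\cite{Mal81} (for $d=1$) and Rodrigues~\cite{Rod92} proved an analogue of the Levelt-Turrittin theorem. It decomposes $\M$ over the ring of \emph{formal} operators of fractional order. This decomposition diverges in general.

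\subsection{}
In this paper we give the convergent classification. We determine exactly how the formal decomposition can diverge, and we show that this divergence, observed on one transversal slice, determines the system and its morphisms. We also prove the analogue of the Hukuhara-Turrittin theorem. We now describe the objects involved.

\subsection{}
After a quantized contact transformation, $X=\C^d_x\times\C^m_y$ and $\M$ is supported in $V=\{\xi=0\}$, where $(x,y;\xi,\eta)$ are the coordinates of $T^*X$. We work at a point $p\in V$ with $x=0$ and $\eta\ne0$. Let $\A_\Z$ be the ring of germs of microdifferential operators $P(x,y,D_y)$. Then $\M$ is a finitely generated $\A_\Z$-module with a flat connection in the variables $x$.

Allowing homogeneous terms of rational degree, we get rings
\[
\A_\Z\subset\A\subset\A^\kappa\subset\hA\qquad(0<\kappa\le1).
\]
Here $\hA$ consists of formal symbols, $\A^\kappa$ of those whose term of degree $-j$ is bounded by $C^{j+1}\Gamma(1+j/\kappa)$, and $\A=\A^1$ of the convergent ones. A subscript $0$ indicates symbols independent of $x$. The formal monodromy $\sigma$ multiplies the term of degree $-j$ by $e^{2\pi\sqrt{-1}j}$.

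\subsection{}
An \emph{exponent} is a finite sum $\vphi(x,y,\eta)$ of homogeneous functions with rational degrees in $\left]0,1\right[$, vanishing at $x=0$. It determines a scalar system
\[
\shl_\vphi\colon\quad D_{x_i}-a_{\vphi,i}(x,y,D_y)\qquad(i=1,\dots,d),
\]
where $a_\vphi$ is $d_x\vphi$ corrected by commutators. A finite set of exponents is \emph{good} if, for any two distinct elements, the principal symbol of their difference has non-zero $x$-differential at $p$. We call $\M$ \emph{good} if $\M\otimes\A$ is free and $\M\otimes\hA$ is a sum of modules $\shl_\vphi\otimes\hA$, with exponents in a good set.

\subsection{}
A \emph{Stokes module} is a finitely generated $\A_{\Z,0}$-module $L$, with $L\otimes\A_0$ free, together with a $\sigma$-equivariant decomposition into free modules
\[
L\otimes\hA_0=\bigoplus\nolimits_\vphi\hL_\vphi
\]
indexed by a good set of exponents. The projectors $\pi_\vphi$ of this decomposition are subject to one condition:
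\[
\sum_{\ord(\psi-\vphi)<\kappa}\pi_\psi\quad\text{has entries in $\A_0^\kappa$, for all $\vphi$ and $\kappa$.}
\]
No differential equation enters this definition. For a good system $\M$, let $\St(\M)$ be its restriction to $x=0$, with the induced formal decomposition.

Denote by $\Ef_X$ the ring of tempered microlocal operators, that is, of holomorphic microlocal operators with symbols of polynomial growth. Unlike $\E_X^\infty$, it acts on tempered microfunctions~\cite{And94}.

\begin{theorem*}
\bnum
\item Any coherent $\E_X$-module is good, after a quantized contact transformation, on a dense open subset of the non-Lagrangian components of its support.
\item The functor $\St$ is an equivalence between the category of good systems and that of Stokes modules.
\item Over $\Ef_X$, a good system is isomorphic to the direct sum of the scalar systems $\shl_\vphi$ occurring in its formal decomposition.
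\ee
\end{theorem*}

Part (i) is a form of the theorem of Malgrange and Rodrigues, and we include a proof only to have it in the shape we need. Parts (ii) and (iii) are, to our knowledge, new.

\subsection{}\label{sse:introkey}
The main step does not require goodness. It says that a flat connection of order at most $\kappa$ with coefficients in $\A^\kappa$ has a convergent model, and that this model may be prescribed freely at $x=0$ (Theorem~\ref{thm:model}). To prove it, we split the large parameter $|\eta|$ into two. A formal copy carries the non-commutativity and is absorbed into a Banach algebra. The other copy is central and varies in sectors. We solve a factorization problem in the second copy, restore homogeneity by integrating along the Euler flow, and identify the two copies again.

\subsection{}
The tools have classical commutative models. The factorization of exponentially small cocycles goes back to Malgrange and Sibuya (see~\cite{Sib90}), and we use it in the manner of the Zakharov-Shabat dressing. For Gevrey estimates in singular perturbations, see~\cite{CRSS00}. The closest commutative analogue of (ii) is Domrin's description~\cite{Dom06} of germs of Zakharov-Shabat potentials by Gevrey scattering data. Stokes operators of a different kind were attached by Uchikoshi~\cite{Uch98} to microhyperbolic equations degenerating on a hyperplane.

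Our result is narrower than that of~\cite{DK16} in two respects. It is generic: singular points of the support are not treated, and at turning points we prove only the statements of \S\ref{sse:turning}. It is also not purely topological. This is to be expected, since the moduli are infinite-dimensional (see \S\ref{sse:Stokes}).

\subsection{}
The paper is organized as follows.

Section~\ref{se:notations} sets up the rings of symbols and proves a convergence criterion.

Section~\ref{se:expo} introduces the scalar systems, and a twist which replaces the missing tensor product.

In Section~\ref{se:normal} we obtain the formal decomposition and its Gevrey estimates.

Section~\ref{se:model} contains the construction outlined in \S\ref{sse:introkey}.

In Section~\ref{se:RH} we prove parts (ii) and (iii) of the theorem and work out an example.

\section{Notations and complements}\label{se:notations}

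Modules are right modules. The letter $C$ denotes various constants. For microdifferential operators we refer to~\cite{SKK73,Sch85}.

\subsection{Symbols}
Let $x\in\C^d$ and $y,\eta\in\C^m$, with $m\ge1$ and $\eta=(\eta_1,\eta')$. Let $p$ be the point $x=y=0$, $\eta=(1,0)$. Denote by $\hW$ the ring of series
\[
P=\sum_{j\in N^{-1}\Z,\ j\ge-\ell}\hbar^jP_j(x,y,\eta),\qquad
PQ=\sum_\alpha\frac{\hbar^{|\alpha|}}{\alpha!}\,\partial_\eta^\alpha P\cdot\partial_y^\alpha Q,
\]
whose coefficients are holomorphic on a common neighborhood of $p$. The integers $N$ and $\ell$ depend on $P$. If $j$ is the least index with $P_j\ne0$, then $\ord P=-j$, and $P_j$ is the principal symbol. For scalar symbols, $\ord[P,Q]\le\ord P+\ord Q-1$.

For a rational $\kappa\in\left]0,1\right]$, let $\W^\kappa$ consist of the series such that
\[
|P_j|\le C^{j+1}\Gamma(1+j/\kappa)\qquad(j\ge0)
\]
on a neighborhood of $p$. The elements of $\W^1$ are called \emph{convergent}. Note that $\W^\kappa$ grows as $\kappa$ decreases.

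The operator $\delta=\hbar\partial_\hbar+\sum\eta_i\partial_{\eta_i}$ is a derivation. We denote its kernels on $\hW$, $\W^\kappa$, $\W^1$ by $\hA$, $\A^\kappa$, $\A$. Setting $\hbar=1$ identifies them with the rings of the introduction. The automorphism $\sigma$ sends $\hbar^j$ to $e^{2\pi\sqrt{-1}j}\hbar^j$, and $\A_\Z$ is its ring of invariants in $\A$. We set $\tau=\hbar^{-1}\eta_1$, and we write $P(0)$ for the restriction of $P$ to $x=0$.

\subsection{Norms}\label{sse:norms}
We use Sj\"ostrand's version~\cite[\S1]{Sjo82} of the norms of Boutet de Monvel-Kr\'ee~\cite{BK67}, with a Gevrey weight. Let $U_s$ be the polydisc of radius $s$ centered at $p$, and fix $0<\rho<1$. For a differential operator $T$, let $|T|_\mu$ be the least constant such that
\[
\sup_{U_s}|Tf|\le|T|_\mu\Bigl(\frac{\mu}{t-s}\Bigr)^{\mu}\sup_{U_t}|f|
\qquad(0<s<t\le\rho)
\]
for holomorphic $f$. Dividing $[s,t]$ in the ratio $\mu:\mu'$ gives $|TT'|_{\mu+\mu'}\le|T|_\mu|T'|_{\mu'}$.

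Fix a denominator $N$, with $N\kappa\in\Z$. Left multiplication by a symbol $P$ of order $\le0$ is the operator $\sum\hbar^jP^{(j)}$, where
\begin{equation}\label{eq:left}
P^{(j)}=\sum_{i+|\alpha|=j}\frac1{\alpha!}\,(\partial_\eta^\alpha P_i)\,\partial_y^\alpha .
\end{equation}
Hence, for $\theta>0$, the norm $\|P\|=\sum_j\theta^j|P^{(j)}|_{j/\kappa}$ defines a Banach algebra. The same goes for matrices. From $P_j=P^{(j)}1$ and Cauchy's inequalities we get the following facts.
\bna
\item One has $|P_j|\le\|P\|\,C^j\,\Gamma(1+j/\kappa)$ on $U_{\rho/2}$.
\item Any $P\in\W^\kappa$ of order $\le0$ has finite norm for small $\rho$ and $\theta$. By choosing first $\rho$ and then $\theta$, one makes $\|P-P_0(p)\|$ as small as one likes.
\item One has $\|\hbar^\kappa\partial_{x_i}P\|\le2\theta^\kappa\|P\|$, since $(\partial_{x_i}P)^{(j)}=[\partial_{x_i},P^{(j)}]$ and $|\partial_{x_i}|_1\le1$.
\ee
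In particular, $\W^\kappa$ is a ring, and a matrix of order $\le0$ over $\A^\kappa$ with $P_0(p)$ invertible is invertible. We will often use the following consequence.

\begin{lemma}\label{lem:trunc}
For $G\in\GL_r(\hA)$, a sufficiently long truncation $G'$ of $G$ belongs to $\GL_r(\A)$, and both $G'^{-1}G-1$ and $GG'^{-1}-1$ have order $\le-1$.
\end{lemma}

\begin{proof}
Let $G''$ be a long truncation of $G^{-1}$. Then $G'G''$ and $G''G'$ are convergent and differ from $1$ in negative order. So $G'$ is invertible over $\A$, and $\ord G'^{-1}$ stays bounded as the truncation gets longer.
\end{proof}

We denote by $\BA$ the Banach algebra of $r\times r$ matrices independent of $x$ obtained for $\kappa=1$. We shrink $\rho$ and $\theta$ whenever needed. A convergent matrix of order $\le0$ is then the same as a germ of holomorphic function of $x$ with values in $\BA$.

\subsection{Connections}
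A \emph{connection} over one of the rings $\A_\Z$, $\A^\kappa$, $\hA$ is a module with commuting additive maps $\nabla_1,\dots,\nabla_d$ such that $\nabla_i(uP)=(\nabla_iu)P+u\,\partial_{x_i}P$. In a basis, $\nabla=d-\Omega$, where $d$ is the differential in $x$ and the matrix $\Omega=\sum\Omega_idx_i$ is \emph{flat}, i.e.\ $d\Omega=\Omega\wedge\Omega$. A morphism from $\Omega$ to $\Omega'$ is a matrix $U$ with $dU=\Omega'U-U\Omega$. For invertible $U$ we write this as
\[
\Omega'=U[\Omega]:=dU\,U^{-1}+U\Omega U^{-1}.
\]

Let $E=\sum x_i\partial_{x_i}$. The \emph{radial part} of $\Omega$ is $R=\iota_E\Omega=\sum x_i\Omega_i$. Contracting the flatness relation with $E$ gives
\begin{equation}\label{eq:radialflat}
(E+1)\Omega_i=\partial_{x_i}R+[R,\Omega_i].
\end{equation}
Let $\Omega,\Omega'$ be flat, with radial parts $R,R'$, and assume that $EU=R'U-UR$. Then $\beta=dU-\Omega'U+U\Omega$ satisfies $\iota_E\beta=0$ and $d\beta=\Omega'\wedge\beta+\beta\wedge\Omega$. Hence
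\begin{equation}\label{eq:beta}
(E+1)\beta_i=R'\beta_i-\beta_iR.
\end{equation}
Since $R$ and $R'$ vanish at $x=0$, the Taylor series of $\beta$ in $x$ is zero. Thus, over $\hW$, the radial equation already implies that $U$ is a morphism. For the same reason, a morphism $U$ is determined by $U(0)$.

\begin{lemma}\label{lem:conv}
Let $c\in\{0,1\}$. Let $R,R'$ be convergent matrices of order $\le1$ vanishing at $x=0$, and let $U$ be a matrix over $\hW$ with
\[
(E+c)U=R'U-UR+F.
\]
If $F$ and $U(0)$ are convergent, then so is $U$.
\end{lemma}

\begin{proof}
Set $Jf(x)=\int_0^1s^{c-1}f(sx)\,ds$. Let $U^{[0]}=U(0)+JF$ if $c=0$, and $U^{[0]}=JF$ if $c=1$. Let $U^{[n+1]}=J(R'U^{[n]}-U^{[n]}R)$. Then $U=\sum U^{[n]}$ as a Taylor series in $x$. Choose $\ell\ge0$ with $\ord U^{[0]}\le\ell$. The norms of $\hbar R(x)$ and $\hbar R'(x)$ are at most $C|x|$, so
\[
\|\hbar^{\ell+n}U^{[n]}(x)\|\le C\,(C|x|)^n/n!.
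\]
By \S\ref{sse:norms}~(a), the coefficient of $\hbar^j$ in $U^{[n]}$, for $j\ge0$, is bounded by
\[
C^{j+n+1}\,\Gamma(1+j+\ell+n)\,|x|^n/n!\ \le\ C_1^{j+1}\,\Gamma(1+j)\,(C_1|x|)^n .
\]
It remains to sum over $n$ for $|x|\le1/(2C_1)$.
\end{proof}

\begin{corollary}\label{cor:conv}
\bnum
\item A formal morphism $U$ between convergent flat forms of order $\le1$ is convergent as soon as $U(0)$ is.
\item A formal flat form is convergent as soon as its radial part is convergent and of order $\le1$.
\ee
\end{corollary}

We also recall from \cite[Chap.~II, \S5.2]{SKK73} that a convergent flat form $\Omega$ of order $\le1$ has an invertible fundamental solution of infinite order: $dY=\Omega Y$, $Y(0)=1$. It is given by the Picard series above.

\subsection{Microdifferential systems}\label{sse:systems}
Let $X=\C^d\times\C^m$ and $V=\{\xi=0\}\subset T^*X$. By a \emph{system} we mean a germ at $p\in V$ of coherent $\E_X$-module supported in $V$. Set $\nabla_iu=-uD_{x_i}$.

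The division theorem for microdifferential operators (\cite[Chap.~II]{SKK73}, \cite{Sch85}) gives the following standard description. The category of systems is equivalent to that of finitely generated connections over $\A_\Z$ having a good filtration for which each $\nabla_i$ has order $\le1$ and nilpotent symbol.

This condition holds if $\M\otimes\A$ has a basis in which $\ord\Omega<1$. Indeed, if $N$ is a common denominator and $F$ is the filtration by integral order in this basis, then $\nabla_i^NF_k\subset F_{k+N-1}$.

\subsection{Sectorial symbols}\label{sse:sect}
Fix a denominator $N$, and let $\eps$ be a new central variable. Set
\[
\delta'=\delta+N^{-1}\eps\partial_\eps .
\]
We say that a function of $\eps$ with values in symbols is \emph{homogeneous} if it is killed by $\delta'$.

Let $\shs$ be the ring of germs of functions $P(\eps)$, defined on a small sector about the positive real axis, such that $(\eps\hbar)^\ell P$ is for some $\ell$ a bounded holomorphic function of $(\eps,x)$ with values in $\BA$ (for $r=1$). With $P\in\shs$ we associate the series
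\[
\sum\nolimits_j\eta_1^{-j}\,P_j(\eta_1^{-1/N},x,y,\eta/\eta_1),
\]
defined for large $\eta$ in an $\R_{>0}$-conic neighborhood of $p$. Its terms are bounded by $C^{j+1}\Gamma(1+j)|\eta|^{C-j}$.

By the symbol calculus of \cite{Aok84,AHY17}, such a series defines a holomorphic microlocal operator. Its symbol is the sum over $j\le c|\eta|$, for small $c>0$, modulo exponentially decreasing functions, and operators compose by the Leibniz rule. We thus get an element of $\Ef_{X,p}$, which we call the \emph{realization} of $P$.

Realization kills the ideal $(\eps-\hbar^{1/N})\shs$, since the sum telescopes. For homogeneous $P$, the series equals $\sum h^jP_j(h^{1/N},x,y,h\eta)$ for any constant $h$ close to $1/\eta_1$. Hence realization is multiplicative on homogeneous elements.

We shall use two classical theorems on functions with values in a Banach space (see \cite{Bal00}). Let $k>0$, and cover a punctured disc by finitely many sectors of opening less than $\pi/k$. Call \emph{$k$-family} a family of bounded holomorphic functions on these sectors whose differences on overlaps are $O(e^{-c|\eps|^{-k}})$ for some $c>0$.
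\begin{itemize}
\item (Ramis-Sibuya) The members of a $k$-family have a common asymptotic expansion $\sum f_n\eps^n$, with $\|f_n\|\le C^{n+1}\Gamma(1+n/k)$.
\item (Borel-Ritt) Every such series is the expansion of a $k$-family.
\end{itemize}

Let $k=N\kappa$, and let $(P_l)$ be a $k$-family of $\BA$-valued holomorphic functions of $x$. Substituting $\eps=\hbar^{1/N}$ in its expansion gives a matrix over $\W^\kappa$, by \S\ref{sse:norms}~(a). We call this matrix the \emph{specialization} of $(P_l)$. Specialization is a ring homomorphism, commutes with $E$, and carries $\delta'$ to $\delta$.

\begin{lemma}\label{lem:lift}
Any matrix $P$ of order $\le0$ over $\A^\kappa$, with denominator $N$, is the specialization of a homogeneous $k$-family. If $P$ is independent of $x$, or vanishes at $x=0$, the family can be chosen likewise.
\end{lemma}

\begin{proof}
Write $P=\sum_{n\ge0}(\hbar/\eta_1)^{n/N}f_n(x,y,\eta'/\eta_1)$. Let $(f^l)$ be a $k$-family of bounded holomorphic functions with expansion $\sum f_n\eps^n$. Take $P_l=f^l(\eps\eta_1^{-1/N},x,y,\eta'/\eta_1)$, on slightly smaller sectors. If $P(0)=0$, subtract $P_l(0)$.
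\end{proof}

\section{Exponential modules}\label{se:expo}

\subsection{Exponents}
An \emph{exponential form} is a scalar flat form over $\A$ of order $<1$. An \emph{exponent} is an element $\vphi\in\A$ with $\vphi(0)=0$, all of whose terms have order in $\left]0,1\right[$.

\begin{lemma}\label{lem:exp}
\bnum
\item For any exponent $\vphi$ there is a unique exponential form $a_\vphi$ with radial part $E\vphi$.
\item For $\vphi\ne\psi$, the principal symbol of $a_\vphi-a_\psi$ is the differential in $x$ of that of $\vphi-\psi$.
\item Any scalar flat form over $\hA$ of order $<1$ differs from a unique $a_\vphi$ by a form of order $\le0$.
\ee
\end{lemma}

\begin{proof}
Set $R=E\vphi$. The operator $[R,\cdot\,]$ lowers the order by at least $1-\ord\vphi$, so \eqref{eq:radialflat} has a unique formal solution $a$. Then $\iota_Ea-R$ vanishes at $x=0$ and solves $Eu=[R,u]$, so it is zero. The curvature $K=da-a\wedge a$ satisfies $\iota_EK=0$. The Bianchi identity then gives $(E+2)K_{ij}=[R,K_{ij}]$, so $K=0$. Finally, $a$ is convergent by Corollary~\ref{cor:conv}~(ii). This proves (i).

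Let $a,a'$ be scalar flat forms of order $<1$, with radial parts $R,R'$. By \eqref{eq:radialflat},
\[
(E+1)(a_i-a'_i)=\partial_{x_i}(R-R')+[R-R',a_i]+[R',a_i-a_i'].
\]
Thus $a-a'$ and $R-R'$ have the same order, and the commutators do not affect the principal symbols. Since $\partial_{x_i}E=(E+1)\partial_{x_i}$, we get (ii). For (iii), take for $E\vphi$ the part of $R$ of positive order.
\end{proof}

We denote by $\shl_\vphi$ the connection $(\A,d-a_\vphi)$. A finite family of exponential forms is \emph{good} if the difference of any two distinct members has positive order, and principal symbol non-zero at $p$. A set of exponents is good if the forms $a_\vphi$ make up a good family.

\subsection{Twist}
Our coefficients do not commute, so there is no tensor product of connections. The next lemma provides a substitute.

\begin{lemma}\label{lem:twist}
Let $a$ be an exponential form. There is an automorphism $\alpha$ of $\hW$ with the following properties.
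\bnum
\item It commutes with $\delta$, fixes the powers of $\hbar$, preserves orders and principal symbols, and is the identity at $x=0$.
\item One has $d(\alpha P)-\alpha(dP)=[a,\alpha P]$.
\item Both $\alpha$ and $\alpha^{-1}$ preserve each $\W^\kappa$. They also act on $\shs$, if $N$ is a denominator for $a$.
\ee
\end{lemma}

\begin{proof}
Let $R=\iota_Ea$. Define $\alpha P$ as the value at $s=1$ of the solution of
\[
\partial_su=[s^{-1}R(sx),u],\qquad u|_{s=0}=P.
\]
The right hand side is a derivation which lowers the order. So the Picard series converges formally and defines an automorphism satisfying (i). Its inverse is obtained by integrating from $s=1$ to $s=0$.

The construction is pointwise in $x$, so it is enough to check (ii) for $P$ independent of $x$. Then $E(\alpha P)=[R,\alpha P]$, and (ii) follows from \eqref{eq:beta}.

Let $f(x,y,\eta)$ be a holomorphic function bounded by $1$ on $U_\rho$. The estimate in the proof of Lemma~\ref{lem:conv} applies to the Picard series of $\alpha^{\pm1}f$. It bounds the coefficient of $\hbar^j$ by $C^{j+1}\Gamma(1+j)$ on a smaller polydisc, uniformly in $f$. Now (iii) follows from $\alpha^{\pm1}P=\sum\hbar^j\alpha^{\pm1}P_j$.
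\end{proof}

By (ii), the \emph{twist}
\[
\Omega\longmapsto a+\alpha\Omega,\qquad U\longmapsto\alpha U
\]
is an automorphism of the category of flat forms over $\A^\kappa$ or $\hA$. It does not change morphisms at $x=0$. It also preserves the principal symbols of differences of forms, and hence good families.

\begin{lemma}\label{lem:hom}
Let $a,b$ be exponential forms.
\bnum
\item A formal flat form $\Omega$ with $\ord(\Omega-a)\le0$ is formally isomorphic to the scalar matrix $a$.
\item If $\ord(a-b)>0$, any formal morphism from $a$ to $b$ is zero.
\item Any element of $\hA_0$ is the value at $x=0$ of a unique formal endomorphism of $a$.
\ee
\end{lemma}

\begin{proof}
By twisting we may assume $a=0$. In (i), the equation $EG=RG$ with $G(0)=1$ is a triangular system of linear ordinary differential equations along rays, for the coefficients of $G$. We can thus solve it in order $\le0$. In (ii), the equation $dU=bU$ is impossible for $U\ne0$, by comparing orders. Part (iii) is clear.
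\end{proof}

\section{Normal form of microdifferential systems}\label{se:normal}

\subsection{Splitting}

\begin{lemma}\label{lem:split}
Let $0<\kappa<1$. Let $\Omega$ be a flat form of order $\le\kappa$ over $\hA$, written in blocks $\Omega^{\mu\nu}$ for $\mu,\nu=1,2$. Assume that $\Omega_1^{12}$ and $\Omega_1^{21}$ have order $<\kappa$, and that the symbols of order $\kappa$ of $\Omega_1^{11}$ and $\Omega_1^{22}$ have no common eigenvalue at $p$. Then there are $Z,Z'$ of negative order such that
\[
\Omega=\begin{pmatrix}1&Z'\\Z&1\end{pmatrix}
\left[\begin{pmatrix}\Omega^{11}+\Omega^{12}Z&0\\0&\Omega^{22}+\Omega^{21}Z'\end{pmatrix}\right].
\]
If $\Omega$ is defined over $\A^\kappa$, so are $Z$ and $Z'$.
\end{lemma}

\begin{proof}
Set $\omega=\hbar^\kappa\Omega_1$. The $dx_1$-component of the equation for $Z$ is
\[
\hbar^\kappa\partial_{x_1}Z=\omega^{21}+\omega^{22}Z-Z\omega^{11}-Z\omega^{12}Z.
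\]
The map $Z\mapsto\omega_0^{22}Z-Z\omega_0^{11}$ is invertible near $p$. So there is a unique formal solution of negative order. It satisfies $\delta Z=0$, because $\delta Z$ solves the linearized equation.

Assume that $\Omega$ is defined over $\A^\kappa$. Set $B^\mu=\omega_0^{\mu\mu}(p)$, and rewrite the equation as
\[
B^2Z-ZB^1=\hbar^\kappa\partial_{x_1}Z-\omega^{21}-(\omega^{22}-B^2)Z+Z(\omega^{11}-B^1)+Z\omega^{12}Z.
\]
The left hand side is an invertible operator with constant coefficients. By \S\ref{sse:norms}~(b) and (c), the right hand side and its Lipschitz constant are as small as we like on the unit ball of the symbols of negative order. The contraction principle shows that $Z$ is defined over $\A^\kappa$. The same applies to $Z'$.

After this change of basis, $\Omega_1$ is block diagonal. By flatness, the lower left block $Q$ of any $\Omega_i$ then satisfies $\partial_{x_1}Q=\Omega_1^{22}Q-Q\Omega_1^{11}$. Its principal symbol must vanish, so $Q=0$. The upper right block is treated in the same way.
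\end{proof}

\subsection{Good systems}

\begin{definition}
A free connection over $\A$ is \emph{good} if it is formally isomorphic to a finite sum of modules $\shl_\vphi$, with exponents in a good set. A system $\M$ is good if $\M\otimes_{\A_\Z}\A$ is free and good.
\end{definition}

If $\M$ is good, Lemma~\ref{lem:hom}~(ii) shows that the isotypic decomposition
\[
\hM:=\M\otimes\hA=\bigoplus\nolimits_\vphi\hM_\vphi
\]
is unique and functorial.

\begin{theorem}[{cf.~\cite{Mal81,Rod92}}]\label{thm:generic}
Let $\M$ be a coherent $\E_X$-module. On a dense open subset of the non-Lagrangian components of its support, $\M$ is carried to a good system by a quantized contact transformation.
\end{theorem}

\begin{proof}
Goodness is an open condition. So we may move the base point finitely many times, by arbitrarily small amounts. After such a move, any finitely many non-zero symbols are invertible. We can therefore do linear algebra as over a skew field valued by the order.

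\smallskip\noindent(i)
At a generic point the support is a regular involutive submanifold, and by \cite{SKK73} we may assume that it is $V$. Generically the graded module of $\M$ is free. Then $\M$ is free over $\A_\Z$, with $\ord\Omega\le1$, and the symbols of order $1$ of the $\Omega_i$ are commuting nilpotent matrices. Make them strictly triangular, and multiply the basis vectors by suitable small powers of $\tau$. This \emph{shearing} gives $\ord\Omega<1$.

We now show, by induction on $r$, that a formal flat form of rank $r$ and order $<1$ is generically isomorphic to a diagonal one of order $<1$. This is enough, by Lemmas~\ref{lem:exp}~(iii) and \ref{lem:hom}~(i), since any finite set of exponents is good at a generic point.

\smallskip\noindent(ii)
Let $N$ be a denominator for $\Omega$. For each basis vector $e$ and each $i$, write the shortest relation
\[
\nabla_i^ne=\sum\nolimits_{j<n}(\nabla_i^je)\,c_j\qquad(n\le r).
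\]
Let $s$ be the largest of $0$ and all the numbers $\ord c_j/(n-j)$. Then $s\in(N\,r!)^{-1}\Z$. We claim that $s$ is the least non-negative number such that $\ord\Omega\le s$ in some basis. In particular, $s<1$.

Set $T_iu=(\nabla_iu)\tau^{-s}$. The vectors $T_i^je$, for $j<n$, span a $T_i$-stable module over the symbols of order $\le0$. So the powers of each $T_i$ are uniformly bounded. Since the $T_i$ commute, the images of the basis under all monomials in the $T_i$ span a bounded module. Orders lie in a discrete group, so this module is generically free. In any of its bases, $\ord\Omega\le s$.

If $s>0$, a relation attaining the maximum gives a companion matrix with non-nilpotent symbol. Then the powers of the corresponding $T_i$ do not tend to zero, and no basis has $\ord\Omega<s$. This proves the claim.

\smallskip\noindent(iii)
If $s=0$, we conclude by Lemma~\ref{lem:hom}~(i). Otherwise, take a basis with $\ord\Omega=s$. The symbols of order $s$ of the $\Omega_i$ commute. If one of them has two distinct eigenvalues, we conclude by Lemma~\ref{lem:split} and induction on $r$.

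In the remaining case they have a single joint eigenvalue $\lambda=\sum\lambda_idx_i$. It is non-zero, since otherwise shearing would lower the order. It is characterized by the property that the powers of $u\mapsto(\nabla_iu-u\lambda_i)\tau^{-s}$ tend to zero. Hence $\lambda$ is fixed by $\sigma^N$, and $s\in N^{-1}\Z$.

Moreover, $d\tr\Omega=\tr(\Omega\wedge\Omega)$ is a sum of commutators of scalars, so it has order $\le2s-1<s$. Thus $\lambda=d\vphi$ for an exponent $\vphi$ with denominator $N$. After the inverse of the twist by $a_\vphi$, the symbols of order $s$ are nilpotent. So $s$ decreases, while $N$ is still a denominator in the original basis. This can happen only finitely many times.
\end{proof}

\subsection{Gevrey estimates}

\begin{proposition}\label{pro:gevrey}
Let $\M$ be a good connection over $\A$, and let $\Pi_\vphi$ be the projector of $\hM$ onto $\hM_\vphi$. For all $\vphi$ and $\kappa$, the projector $\sum_{\ord(\psi-\vphi)<\kappa}\Pi_\psi$ is defined over $\A^\kappa$.
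\end{proposition}

\begin{proof}
Write $\Omega=G[\Lambda]$, with $G$ formal and $\Lambda$ diagonal with entries $a_\vphi$. By Lemma~\ref{lem:trunc}, after a convergent change of basis we have $\ord(G-1)\le-1$. Then $\ord(\Omega-\Lambda)<0$.

Suppose that there are several exponents, and let $\kappa_1$ be the largest order of a difference. The relation $\ord(\vphi-\psi)<\kappa_1$ divides the exponents into classes. Apply the inverse of the twist by one of the $a_\vphi$. Then $\Omega$ has order $\kappa_1$, and its principal symbol is scalar on each class. By goodness, after a linear change of the variables $x$, the $dx_1$-components of these scalars are distinct at $p$.

Apply Lemma~\ref{lem:split} repeatedly, and twist back. We get a change of basis over $\A^{\kappa_1}$ which separates the classes. The formula in that lemma shows that we still have $\ord(\Omega-\Lambda)<0$.

Within a class, the largest order of a difference is some $\kappa_2<\kappa_1$. Since $\A^{\kappa_1}\subset\A^{\kappa_2}$, we can repeat the argument in each block. We end with blocks having one exponent. By Lemma~\ref{lem:hom}~(i), they are the $\hM_\vphi$.

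The block corresponding to $\{\psi\,;\,\ord(\psi-\vphi)<\kappa\}$ is split off by changes of basis over rings $\A^{\kappa'}$ with $\kappa'\ge\kappa$. All the other changes of basis commute with its projector.
\end{proof}

\section{Convergent models}\label{se:model}

In this section $\kappa\in\left]0,1\right[$ is rational, $N$ is a common denominator for all the data, and $k=N\kappa$. Goodness is not assumed.

\subsection{Homogeneous factorization}

\begin{lemma}\label{lem:euler}
Let $B$ be a holomorphic function of $(\eps,x)$ near the origin, with values in $\BA$, vanishing at $x=0$. Then there is an invertible function $Q$ of the same kind such that $\delta'Q=BQ$, and $Q=1$ at $x=0$.
\end{lemma}

\begin{proof}
We prescribe $Q=1$ on $\eta_1=1$. For $\eta$ on this hyperplane, set
\[
f(s)=Q(e^{s/N}\eps,\,e^s\hbar,\,x,\,y,\,e^s\eta).
\]
The operators \eqref{eq:left} differentiate only in $y$. So our equation becomes
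\[
\partial_sf=\sum\nolimits_j(e^s\hbar)^j\,B^{(j)}(e^{s/N}\eps,x,y,e^s\eta,\partial_y)\,f,\qquad f(0)=1,
\]
in which $\eps$, $x$ and $\eta'$ are parameters.

The coefficient of this equation is a holomorphic function of $(s,\eps,x,\eta')$. It takes values in the Banach algebra of series $\sum\hbar^jT_j$ of operators in $y$, normed by $\sum\theta^j|T_j|_j$. The fundamental solution thus lies in this algebra. Applying it to $1$ and using \S\ref{sse:norms}~(a), we get a convergent $Q$, uniformly in $(\eps,x)$. Its principal symbol is $1$ at $p$, so it is invertible after shrinking.
\end{proof}

Cover a punctured disc by cyclically ordered sectors $\Sigma_l$, of which only consecutive ones meet. The radius and the sectors may be shrunk, as long as they cover.

\begin{proposition}\label{pro:fact}
Let $S_l$ be homogeneous holomorphic functions of $(\eps,x)$, for $\eps\in\Sigma_l\cap\Sigma_{l+1}$, with values in $\BA$. Assume that $S_l=1$ at $x=0$, and that $\|S_l-1\|\le Ce^{-c|\eps|^{-k}}$. Then there is a homogeneous $k$-family $(H_l)$, with bounded inverses, such that $H_l=1$ at $x=0$ and
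\[
H_{l+1}=H_lS_l .
\]
\end{proposition}

\begin{proof}
Let $\chi_l(\arg\eps)$ be a smooth function on $\Sigma_l$, supported in $\Sigma_l\cap\Sigma_{l+1}$ and equal to $1$ near the edge of $\Sigma_l$ which lies in $\Sigma_{l+1}$. Set $F_l=1+\chi_l(S_l^{-1}-1)$. Shrink $\Sigma_{l+1}$ so that it meets $\Sigma_l$ only where $\chi_l=1$. Then $F_{l+1}=F_lS_l$.

Hence $\mu=(\partial_{\bar\eps}F_l)F_l^{-1}$ is independent of $l$. It is bounded on the punctured disc. Let $T$ be the Cauchy transform of this disc, a right inverse of $\partial_{\bar\eps}$ whose norm on bounded functions tends to zero with the radius. For a small radius, the equation $K=1-T(K\mu)$ has a solution close to $1$, holomorphic in $x$.

The functions $H_l=KF_l$ are holomorphic, and they have all the required properties except homogeneity. Since $\delta'S_l=0$, the function $B=(\delta'H_l)H_l^{-1}$ is independent of $l$. By Cauchy's inequalities it is bounded after shrinking, so it is holomorphic at $\eps=0$. It vanishes at $x=0$. Take $Q$ as in Lemma~\ref{lem:euler}, and replace $H_l$ with $Q^{-1}H_l$.
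\end{proof}

\subsection{Existence of convergent models}

\begin{theorem}\label{thm:model}
Let $\Theta$ be a flat form over $\A^\kappa$, of rank $r$ and order $\le\kappa$. There is $H\in\GL_r(\A^\kappa)$, with $H^{\pm1}$ of order $0$ and $H(0)=1$, such that $H[\Theta]$ is convergent. It is unique up to left multiplication by a convergent matrix.
\end{theorem}

\begin{proof}
Uniqueness follows from Corollary~\ref{cor:conv}~(i). We prove existence.

\smallskip\noindent(i)
Choose a $k$-family $(\omega_l)$ such that
\begin{equation}\label{eq:lifts}
\omega_l|_{x=0}=0,\qquad\delta'(\eps^{-k}\omega_l)=0,\qquad
(\omega_l)\text{ specializes to }\hbar^\kappa\iota_E\Theta.
\end{equation}
For instance, apply Lemma~\ref{lem:lift} to $\tau^{-\kappa}\iota_E\Theta$ and multiply on the left by $\eta_1^\kappa$. Solve in $\BA$ the ordinary differential equations
\[
EY_l=\eps^{-k}\omega_lY_l,\qquad Y_l|_{x=0}=1.
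\]
By uniqueness of solutions, $Y_l$ is homogeneous. By Gronwall's inequality,
\[
\|Y_l^{\pm1}\|\le C\exp\bigl(C|x|\,|\eps|^{-k}\bigr).
\]
This is where the bound on the order of $\Theta$ is used. We have
\[
E(Y_l^{-1}Y_{l+1})=\eps^{-k}\,Y_l^{-1}(\omega_{l+1}-\omega_l)Y_{l+1},
\qquad\|\omega_{l+1}-\omega_l\|\le C|x|\,e^{-c|\eps|^{-k}}.
\]
For small $x$ the decay beats the growth. So $Y_l^{-1}Y_{l+1}-1$ is exponentially small, and so is $S_l-1$, where
\[
S_l=Y_lY_{l+1}^{-1}.
\]

\smallskip\noindent(ii)
Let $(H_l)$ be given by Proposition~\ref{pro:fact}. Then $H_lY_l$ is independent of $l$, and hence so is
\begin{equation}\label{eq:dress}
\omega'=\eps^k\,E(H_lY_l)\,(H_lY_l)^{-1}=\eps^k(EH_l)H_l^{-1}+H_l\omega_lH_l^{-1}.
\end{equation}
The last expression is bounded. Thus $\omega'$ is a convergent power series in $\eps$ with coefficients in $\BA$, and $\omega'(\hbar^{1/N})$ is a convergent symbol.

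\smallskip\noindent(iii)
Let $H$ be the specialization of $(H_l)$. Since $H_l$ is homogeneous, $H\in\GL_r(\A^\kappa)$. Both $H^{\pm1}$ have order $0$, and $H(0)=1$. Specializing \eqref{eq:dress}, we find
\begin{equation}\label{eq:radialnew}
\iota_E\bigl(H[\Theta]\bigr)=\hbar^{-\kappa}\,\omega'(\hbar^{1/N}).
\end{equation}
So the flat form $H[\Theta]$ has a convergent radial part. By Corollary~\ref{cor:conv}~(ii), it is convergent.
\end{proof}

Note that the lifts $\omega_l$ were not required to come from flat forms. Flatness is used only after specialization.

Let us call two convergent flat forms $\Omega^0$ and $\Omega$ \emph{sectorially equivalent} if there is a homogeneous $W\in\GL_r(\shs)$ with
\[
EW\equiv(\iota_E\Omega)W-W(\iota_E\Omega^0)\pmod{\eps-\hbar^{1/N}}.
\]
This relation is transitive. It is compatible with direct sums and, by Lemma~\ref{lem:twist}, with twists.

\begin{corollary}\label{cor:dress}
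Let $\Omega^0$ be a convergent flat form of order $\le\kappa$. Let $G_0\in\GL_r(\A_0^\kappa)$, with $\ord(G_0-1)<0$. There is $G\in\GL_r(\A^\kappa)$, with $G^{\pm1}$ of order $0$ and $G(0)=G_0$, such that $G[\Omega^0]$ is convergent and sectorially equivalent to $\Omega^0$.
\end{corollary}

\begin{proof}
Let $(G_l)$ be the family given by the proof of Lemma~\ref{lem:lift} for $G_0$. Its members tend to $1$ as $\eps\to0$, so they are invertible. The family
\[
\omega_l=G_l\,(\hbar^\kappa\iota_E\Omega^0)\,G_l^{-1}
\]
satisfies \eqref{eq:lifts} for $\Theta=G_0[\Omega^0]$. Run the above proof with this choice, and set $G=HG_0$.

Let $W=H_lG_l$, for a sector containing the positive axis. By \eqref{eq:dress},
\[
EW=\eps^{-k}\omega'W-W\eps^{-k}\hbar^\kappa\iota_E\Omega^0.
\]
Since $\omega'$ is a convergent power series, $\omega'(\eps)-\omega'(\hbar^{1/N})$ is divisible by $\eps-\hbar^{1/N}$ over $\shs$. We conclude by \eqref{eq:radialnew}.
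\end{proof}

\section{Riemann-Hilbert correspondence}\label{se:RH}

\subsection{Stokes modules}

\begin{definition}
\bnum
\item A \emph{Stokes module over $\A_0$} is a free $\A_0$-module $L$ of finite rank, with a decomposition $L\otimes\hA_0=\bigoplus\hL_\vphi$ into free modules indexed by a good set of exponents. We require that the projectors $\pi_\vphi$ satisfy, for all $\vphi$ and $\kappa$,
\begin{equation}\label{eq:stokes}
\sum_{\ord(\psi-\vphi)<\kappa}\pi_\psi\in\operatorname{End}(L\otimes\A_0^\kappa).
\end{equation}
\item A \emph{Stokes module} is a finitely generated $\A_{\Z,0}$-module $L$, with such a structure on $L\otimes\A_0$, for which $\sigma\hL_\vphi=\hL_{\sigma\vphi}$.
\ee
In both cases, morphisms are linear maps compatible with the decompositions.
\end{definition}

For a good system, or a good connection over $\A$, set
\[
\St(\M)=\M\big/\textstyle\sum_i\M x_i,
\]
with the decomposition induced by that of $\hM$. Condition \eqref{eq:stokes} holds by Proposition~\ref{pro:gevrey}. For a system, equivariance follows from $\sigma a_\vphi=a_{\sigma\vphi}$ and the uniqueness of the decomposition.

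\begin{theorem}\label{thm:RH}
The functor $\St$ is an equivalence
\bnum
\item between good connections over $\A$ and Stokes modules over $\A_0$,
\item between good systems and Stokes modules.
\ee
\end{theorem}

The proof occupies the next two subsections.

\subsection{Full faithfulness}
Let $\M,\M'$ be good connections over $\A$. As in the proof of Proposition~\ref{pro:gevrey}, they have bases in which their forms have order $<1$. By Lemma~\ref{lem:hom}~(iii), a morphism $\St(\M)\to\St(\M')$ extends uniquely to a morphism $\hM\to\hM'$. By Corollary~\ref{cor:conv}~(i), this extension is convergent. So the functor in (i) is fully faithful.

For systems, the extension of a morphism commuting with $\sigma$ commutes with $\sigma$, by uniqueness. So the functor in (ii) is fully faithful too.

\subsection{Reconstruction}

\begin{proposition}\label{pro:rec}
Let $\Lambda$ be a diagonal flat form whose entries belong to a good family of exponential forms $a$. Let $e_a$ be the corresponding diagonal idempotents. Let $(\pi_a)$ be a complete family of orthogonal idempotents over $\hA_0$ with $\ord(\pi_a-e_a)<0$. Assume that $\sum_{\ord(b-a)<\kappa}\pi_b$ is defined over $\A_0^\kappa$ for all $a$ and $\kappa$.

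Then there is $G\in\GL_r(\hA)$, with $G^{\pm1}$ of order $0$, such that $G(0)e_aG(0)^{-1}=\pi_a$, and $G[\Lambda]$ is convergent and sectorially equivalent to $\Lambda$.
\end{proposition}

\begin{proof}
We argue by induction on the number of forms. For one form, take $G=1$.

In general, the statement is invariant under twists, so we may assume that one of the forms is zero. Then $\kappa=\ord\Lambda$ is the largest order of a difference. Divide the forms into classes $I$ by the relation $\ord(a-b)<\kappa$. Set $e_I=\sum_{a\in I}e_a$, $\pi_I=\sum_{a\in I}\pi_a$, and
\[
G_0=\sum\nolimits_I\pi_Ie_I .
\]
Then $G_0$ is defined over $\A_0^\kappa$, with $\ord(G_0-1)<0$ and $G_0e_IG_0^{-1}=\pi_I$.

The idempotents $G_0^{-1}\pi_aG_0$, for $a\in I$, lie in the block $e_I$. They satisfy the hypotheses there, since $\A_0^\kappa\subset\A_0^{\kappa'}$ for $\kappa'\le\kappa$. There are at least two classes, so the induction hypothesis applies to each block.

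We get a block diagonal $G'$ with $G'(0)e_aG'(0)^{-1}=G_0^{-1}\pi_aG_0$, such that $\Omega^0=G'[\Lambda]$ is convergent and sectorially equivalent to $\Lambda$. Moreover, $\ord\Omega^0\le\kappa$. Let $G''$ be given by Corollary~\ref{cor:dress} for $\Omega^0$ and $G_0$. Then $G=G''G'$ has the required properties.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:RH}]
(i) Let $L$ be a Stokes module over $\A_0$. Take a basis of $L\otimes\hA_0$ adapted to the decomposition, and truncate it by Lemma~\ref{lem:trunc}. We obtain a basis of $L$ in which the $\pi_\vphi$ satisfy the hypotheses of Proposition~\ref{pro:rec}. The connection $\M'$ with form $G[\Lambda]$ is good, and $\St(\M')\simeq L$.

\smallskip\noindent(ii)
Let $L$ be a Stokes module, and let $\M'$ correspond to $L\otimes\A_0$ as in (i). By full faithfulness, the action of $\sigma$ on $L\otimes\A_0$ lifts uniquely to a semilinear bijection of $\M'$ commuting with $\nabla$. Choose $N$ such that $\sigma^N$ fixes both our basis of $L\otimes\A_0$ and the form of $\M'$. By uniqueness, $\sigma^N$ fixes the basis of $\M'$.

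The invariants of $\sigma^N$ in $\M'$ thus form a finitely generated $\A_\Z$-module. It is the sum of the eigenspaces of $\sigma$, and these are permuted cyclically by $\tau^{1/N}$. Hence the module $\M$ of invariants of $\sigma$ is a finitely generated connection over $\A_\Z$, with $\M\otimes\A\simeq\M'$. By \S\ref{sse:systems} it is a system. It is good, and $\St(\M)\simeq L$.
\end{proof}

\subsection{Tempered structure theorem}

\begin{theorem}\label{thm:tempered}
Let $\M$ be a good system, with exponents $\vphi_1,\dots,\vphi_r$ repeated according to their multiplicities. There is an isomorphism at $p$
\[
\M\otimes_{\E_X}\Ef_X\ \simeq\ \bigoplus_{\nu=1}^r\ \Ef_X\Big/\sum_{i=1}^d(D_{x_i}-a_{\vphi_\nu,i})\,\Ef_X .
\]
\end{theorem}

\begin{proof}
Let $\Lambda$ be diagonal with entries $a_{\vphi_\nu}$. By Theorem~\ref{thm:RH} and Proposition~\ref{pro:rec}, $\M\otimes\A$ has a basis whose form $\Omega$ has order $<1$ and is sectorially equivalent to $\Lambda$. By realization, we get an invertible matrix $W$ over $\Ef_{X,p}$, commuting with $x$, such that
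\[
EW=(\iota_E\Omega)W-W(\iota_E\Lambda).
\]
Then $\beta=dW-\Omega W+W\Lambda$ satisfies \eqref{eq:beta}.

Let $Y_\Omega$ and $Y_\Lambda$ be the fundamental solutions of infinite order, and set $\gamma_i=Y_\Omega^{-1}\beta_iY_\Lambda$. Then $(E+1)\gamma_i=0$. On symbols, the inverse of $E+1$ is $f\mapsto\int_0^1f(sx)\,ds$, which preserves exponential decay. Hence $\gamma_i=0$, and $\beta=0$. This means that $(D_{x_i}-\Omega_i)W=W(D_{x_i}-\Lambda_i)$ for all $i$.
\end{proof}

\subsection{Turning points}\label{sse:turning}
Two parts of the theory hold at points which are not good. Say that a free connection has \emph{slope $\le\kappa$} if its form has order $\le\kappa$ in some basis. For example, consider an equation
\[
D_x^r+\sum\nolimits_{j\ge1}P_j(x,y,D_y)\,D_x^{r-j},\qquad\ord P_j\le j-1,
\]
of constant multiplicity $r\ge2$. Shearing its companion matrix shows that it has slope $\le1-1/r$ at every point.

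\begin{proposition}
Let $0<\kappa<1$. The functor $\M\mapsto(\M\otimes\A^\kappa,\M|_{x=0})$ is an equivalence between
\bna
\item free connections of slope $\le\kappa$ over $\A$, and
\item pairs $(\mathcal N,L)$, where $\mathcal N$ is a free connection of slope $\le\kappa$ over $\A^\kappa$, and $L$ is the $\A_0$-module spanned by a basis of $\mathcal N|_{x=0}$.
\ee
\end{proposition}

\begin{proof}
Full faithfulness is Corollary~\ref{cor:conv}~(i). Given $(\mathcal N,L)$, choose a basis of $\mathcal N$ in which the form has order $\le\kappa$. By Lemma~\ref{lem:trunc}, $L$ is spanned by the columns of some $G_0\in\GL_r(\A_0^\kappa)$ with $\ord(G_0-1)<0$. Change the basis by $G_0$, and apply Theorem~\ref{thm:model}.
\end{proof}

\begin{proposition}
Let $B\subset\C^d$ be a connected and simply connected open neighborhood of $0$. Let $\M,\M'$ be given by convergent flat forms of order $\le1$ along the leaf $\{x\in B,\ y=0,\ \eta=(1,0)\}$. If they are good at $x=0$, then the morphisms $\M\to\M'$ along this leaf correspond bijectively to the morphisms $\St(\M)\to\St(\M')$.
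\end{proposition}

\begin{proof}
Fundamental solutions of infinite order exist near each point of the leaf. So a germ of morphism at $x=0$ extends uniquely along the leaf, as a morphism of infinite order. Its homogeneous terms of large degree vanish near $x=0$, and hence everywhere. We conclude by Theorem~\ref{thm:RH}.
\end{proof}

In other words, the Stokes module at one good point determines the system along the leaf, turning points included.

\subsection{Stokes phenomenon}\label{sse:Stokes}
By the theorems recalled in \S\ref{sse:sect}, condition \eqref{eq:stokes} says that the projector in question is represented by functions on sectors in $\eta$ which agree up to $O(e^{-c|\eta|^\kappa})$. Their discrepancies play the role of the Stokes multipliers. Let us make Theorem~\ref{thm:RH} explicit in the first cases.

If there is one exponent, the decomposition carries no information. A connection over $\A$ which is formally isomorphic to $\shl_\vphi^r$ is thus isomorphic to it.

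Let now $\{\vphi,\psi\}$ be good, and set $\kappa=\ord(\vphi-\psi)$. A Stokes module is then a free module with one projector over $\A_0^\kappa$. By the proof of Proposition~\ref{pro:rec}, this projector is conjugate over $\A_0^\kappa$ to a standard one. So the isomorphism classes of connections formally isomorphic to $\shl_\vphi^{r_1}\oplus\shl_\psi^{r_2}$ are in bijection with
\[
\GL_{r_1+r_2}(\A_0)\,\big\backslash\,\GL_{r_1+r_2}(\A_0^\kappa)\,\big/\,\bigl(\GL_{r_1}(\A_0^\kappa)\times\GL_{r_2}(\A_0^\kappa)\bigr).
\]

An extension of $\shl_\psi$ by $\shl_\vphi$ splits formally, by shearing and Lemma~\ref{lem:split}. In its Stokes module, $\hL_\psi$ is the graph of an arbitrary element of $\A_0^\kappa$, defined up to the choice of a convergent splitting of $L$. Hence
\[
\operatorname{Ext}^1(\shl_\psi,\shl_\vphi)\simeq\A_0^\kappa/\A_0 .
\]
All these extensions split over $\hA$, over $\Ef_X$, and by operators of infinite order.

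Finally, let $d=m=1$, $\vphi=x\tau^{1/2}$ and $\psi=0$, so that $\shl_\vphi$ is a factor of the heat equation. For a holomorphic germ $f(x)$, consider
\[
\Omega=\begin{pmatrix}\tau^{1/2}&f(x)\\0&0\end{pmatrix}dx .
\]
The formal splitting is given by the solution of $\partial_xZ=\tau^{1/2}Z+f$. So the class of the extension is
\[
Z(0)=-\sum\nolimits_{n\ge0}f^{(n)}(0)\,\tau^{-(n+1)/2}\ \in\ \A_0^{1/2}/\A_0 .
\]
It vanishes if and only if $|f^{(n)}(0)|\le C^{n+1}\Gamma(1+n/2)$, that is, if and only if $f$ is entire with $|f(x)|\le Ce^{C|x|^2}$. This is the condition, going back to Kowalevski, for the heat equation with initial value $f$ to have a holomorphic solution. Her divergent series are thus the simplest Stokes data of a non-holonomic system.

\end{document}
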